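# No off-diagonal long-range order in a uniform magnetic field in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that interacting particles in three dimensions, in any nonzero uniform magnetic field and at any positive temperature, show neither Bose–Einstein condensation nor fermion pair condensation. The state is not assumed to be translation invariant, so vortex lattice phases are included. For a class of superstable interactions that contains the Lennard-Jones potential, charged correlations decay at least as a power of the distance. For electrons and nuclei with Coulomb forces we exclude pair condensation with a logarithmic rate.

## 1. The problem and previous results

Bose–Einstein condensation means that the one-particle density matrix $\gamma^{(1)}$ has an eigenvalue proportional to the volume. For fermions, Yang's criterion for off-diagonal long-range order (ODLRO) asks the same of $\gamma^{(2)}$ [1]. In mean-field theory, a type II superconductor in a magnetic field and a rotating superfluid both form vortex lattices with ODLRO. Can this order exist in the exact Gibbs state?

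Maki and Takayama [2] and Moore [3] argued that thermal shear waves of the vortex lattice destroy it. For an unscreened field, Moore found that three is the borderline dimension. For rotating superfluids, Baym and Gifford [4] predicted power-law decay in this dimension. These calculations are expansions around an assumed lattice, and their interpretation for superconductors was disputed [5].

To our knowledge, the best rigorous results are the following.

* Sewell [6] and Nieh, Su and Zhao [7] exclude ODLRO in states that are invariant under magnetic translations. A vortex lattice breaks this invariance, and the extension of their argument in [8] allows ODLRO in vortex lattices.
* Kapustin and Spodyneiko [9] and Feistl, Schraven and Warzel [10] prove Mermin–Wagner theorems up to dimension four for systems that conserve every component of the dipole moment. The Hamiltonians below conserve none of them.
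* Tada and Koma [11] prove decay of pair correlations for lattice electrons in a fluctuating gauge field. Those fluctuations are their mechanism, and they are absent for a fixed field.

At zero field, a recent preprint [12] proves condensation at positive temperature for dilute Bose gases with bounded, radial, repulsive, finite-range interactions. That class overlaps ours.

We answer the question negatively for a fixed uniform field. We start from an observation of Chenn and Sigal [13, Lemma 1.2 and Proposition 1.10]: the commutator of two magnetic translations is a gauge transformation, so a state invariant under magnetic translations has no pairing. We make this observation local. A slowly varying gauge transformation can be implemented by slowly varying magnetic translations. In three dimensions this costs so little energy that no invariance of the state is needed.

The underlying relation between phase and shear is known in effective theories [3, 14]. We also use ideas from the relative entropy method of Fröhlich and Pfister [15] and from the complex rotations of McBryan–Spencer and Koma–Tasaki [16].

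## 2. Results

Write $x=(x_\perp,z)\in\mathbb R^3$. Fix $b\ne0$ and $0<\beta<\infty$, and set
$$A=\tfrac b2(-x_2,x_1,0),\qquad \Pi=-i\nabla-A .$$
Consider bosons or fermions with finitely many spin states in a bounded open set $\Lambda$, with Dirichlet boundary conditions and Hamiltonian
$$H=\sum_j\big(\Pi_j^2+V(x_j)\big)+\sum_{i<j}v(x_i-x_j).$$
Here $V$ is bounded and takes values in the Hermitian spin matrices. It may contain a Zeeman term and a pinning potential.

Fix $p\ge0$ and $s>3$. Let $u(r)=r^{-p}$ for $r\le1$ and $u(r)=r^{-s}$ for $r\ge1$, and write $u_{ij}=u(|x_i-x_j|)$. We assume:

**(v1)** $v$ is real, even and $C^3$ away from $0$, with $|x|^k|\nabla^kv(x)|\le Cu(|x|)$ for $0\le k\le3$.

**(v2)** For some $c_0>0$ and all $M$ and distinct $x_1,\dots,x_M$,
$$\sum_{i<j}v(x_i-x_j)\ge c_0\sum_{i<j}u_{ij}-CM .$$

For $p=0$, (v2) is Ruelle's superstability. Examples are all smooth compactly supported even $v\ge0$ with $v(0)>0$, and the Lennard-Jones potential [17, §3.2]. Attraction is allowed, and nothing is assumed small.

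Put
$$d(x)=(|x_\perp|^4+z^2)^{1/2},\qquad D_R(y)=\{x:d(x-y)<R\}.$$
For $R\ge1$,
$$B(y,R^{1/4})\subset D_{\sqrt R}(y)\subset D_R(y)\subset B(y,2R).\tag{2.1}$$

Call a bounded operator $O$ on Fock space **$(y,R)$-charged** if there is an integer $q\neq0$ with the following property. Whenever a one-particle unitary $U$ acts as $e^{i\alpha}$ on functions supported in $D_{\sqrt R}(y)$, and as the identity on functions supported outside $D_R(y)$, its second quantization $\mathbf U$ satisfies
$$\mathbf UO\mathbf U^*=e^{iq\alpha}O .$$
The basic example is an operator that creates $q$ particles in $D_{\sqrt R}(y)$, multiplied by any operator localized outside $D_R(y)$. For a state $\langle\cdot\rangle$ define
$$\delta_R(y)=\sup\{|\langle O\rangle| : O\text{ is $(y,R)$-charged},\ \|O\|\le1\}.$$

**Theorem 1.** Assume (v1) and (v2). Let $\langle\cdot\rangle$ be either

* (a) the grand-canonical Gibbs state in $\Lambda$ at any chemical potential $\mu$, or
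* (b) the canonical Gibbs state of $N\le\varrho|\Lambda|$ particles in a cube $\Lambda$, for any fixed $\varrho$.

There are $C,\eta>0$, independent of $\Lambda,N,y,R$, such that
$$\delta_R(y)\le CR^{-\eta}\tag{2.2}$$
whenever $D_R(y)\subset\Lambda$ and $V$ is constant on $D_R(y)$.

If $\Lambda$ is a large cube and $V$ is constant outside a boundary layer of width one, then
$$\|\gamma^{(1)}\|\le C|\Lambda|^{1-\eta/75}\ \text{ (bosons)},\qquad \|\gamma^{(2)}\|\le C|\Lambda|^{1-\eta/75}\ \text{ (fermions)}.\tag{2.3}$$

Next consider ordinary matter. There are $N$ electrons, which are spin-$\frac12$ fermions of charge $-1$. There are also nuclei of finitely many species, with finite masses, positive integer charges and either statistics. With $\Pi_j=-i\nabla_j-e_jA(x_j)$, let
$$H_C=\sum_j\frac{\Pi_j^2}{2m_j}+V_C,\qquad V_C=\sum_{i<j}\frac{e_ie_j}{|x_i-x_j|}.$$
Constant Zeeman terms may be added.

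**Theorem 2.** In the canonical Gibbs state of a neutral system with $N\le\varrho|\Lambda|$ in a large Dirichlet cube, the two-electron density matrix satisfies
$$\|\gamma^{(2)}\|\le C|\Lambda|(\ln|\Lambda|)^{-1/5}.$$

In films the same method excludes even algebraic order of charged operators.

**Theorem 3.** In two dimensions, assume $s>2$, (v2), and (v1) for all $k$. Let $D_R(y)$ be the disc of radius $R$. Under the remaining hypotheses of Theorem 1(a), $\delta_R(y)\le C_kR^{-k}$ for every $k$.

We do not treat a self-generated magnetic field, hard cores or zero temperature. We do not determine the optimal exponent, and we make no claim about resistance or about positional order of vortices.

Below, constants may depend on the fixed parameters of the model, but never on $\Lambda,N,y,R$. We may assume that $R$ is large.

## 3. A local energy bound

Let $\mathcal N$ be the number operator. In Sections 3–5 we restrict $K=H-\mu\mathcal N$ to the subspace $\mathcal N\le N$, with $N$ finite and arbitrary. Let $Z=\operatorname{Tr}e^{-\beta K}$.

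For a bounded Borel function $w\ge0$ define
$$\bar w(x,x')=\int_0^1w(x+\tau(x'-x))\,d\tau,\qquad w^*(x)=\sup_{|x'-x|<2}w(x'),$$
$$\mathcal E[w]=\sum_j\big(\Pi_j\cdot w(x_j)\Pi_j+w(x_j)\big)+\sum_{i<j}u_{ij}\,\bar w(x_i,x_j).$$
All inequalities are between quadratic forms on the form domain of $\mathcal E[1]$. By (v1) and (v2),
$$c\,\mathcal E[1]-C\mathcal N\le K\le C\,\mathcal E[1].$$

We use a standard entropy bound. If a state $\Gamma$ has one-particle density matrix $\gamma$ and $W\ge1$, then
$$S(\Gamma)\le\varepsilon\operatorname{Tr}(\Pi^2+W)\gamma+C_\varepsilon\int_\Lambda e^{-\varepsilon W}.\tag{3.1}$$
Indeed, apply the Gibbs variational principle to the free gas with one-particle operator $k=\varepsilon(\Pi^2+W)\ge\varepsilon$. Its log-partition function is at most $C_\varepsilon\operatorname{Tr}e^{-k}$. The Golden–Thompson and diamagnetic inequalities bound this trace by a constant times the integral.

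**Lemma 4.** Let $0\le w\le\frac12\min(1,c_0)$, and let $\langle\cdot\rangle_w$ be the Gibbs state of $K-\mathcal E[w]$. The number $n_Q$ of particles in any unit cube satisfies $\langle n_Q^2\rangle_w\le C$. Moreover, for every bounded $g\ge0$,
$$\langle\mathcal E[g]\rangle_w\le C\int g^*,\qquad \operatorname{Tr}e^{-\beta(K-\mathcal E[w])}\le Z\exp\Big(C\int w^*\Big).\tag{3.2}$$
The constants do not depend on $w$.

*Proof.* For small $\varepsilon>0$ let $\theta(x)=\frac12e^{-\varepsilon|x-y|}$ and $\theta_j=\theta(x_j)$. Set
$$m(y)=\Big\langle\sum_j(\Pi_j\cdot\theta_j\Pi_j+\theta_j)+\sum_{i<j}u_{ij}(\theta_i+\theta_j)\Big\rangle_w,\qquad m_*=\sup_ym(y)<\infty .$$
Tile space by unit cubes $Q$ with centres $x_Q$. Since $u$ is bounded below within a cube,
$$\sum_Q\theta(x_Q)\langle n_Q^2\rangle_w\le Cm_*\quad\text{for every }y.\tag{3.3}$$
In particular $\langle n_Q^2\rangle_w\le Cm_*$, and hence
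$$\Big\langle\sum_j\theta_j(1+|x_j-y|)\Big\rangle_w\le C_\varepsilon m_*^{1/2}.\tag{3.4}$$

We now remove particles near $y$ by localization in Fock space [18, Appendix A]. The isometry $\psi\mapsto\sqrt\theta\,\psi\oplus\sqrt{1-\theta}\,\psi$ embeds Fock space into the tensor product of two copies of itself. Let $\Gamma'$ and $\Gamma''$ be the marginals of the image of the Gibbs state $\Gamma$. Their reduced density matrices are those of $\Gamma$, multiplied in each variable by $\sqrt\theta$ and $\sqrt{1-\theta}$ respectively.

The state $\Gamma''$ has at most $N$ particles, and $S(\Gamma)\le S(\Gamma')+S(\Gamma'')$. The variational principle therefore gives
$$\operatorname{Tr}\,(K-\mathcal E[w])(\Gamma-\Gamma'')\le\beta^{-1}S(\Gamma').\tag{3.5}$$
By (3.1) with $W=1+|x-y|$ and by (3.4), the right side is at most $C\varepsilon m_*+C_\varepsilon(1+m_*^{1/2})$.

On the left side, $|\nabla\theta|\le\theta\le\frac12$ gives
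$$|\Pi(\sqrt{1-\theta}\,\psi)|^2\le(1-\theta/2)|\Pi\psi|^2+\theta|\psi|^2 .$$
So the one-body terms contribute at least the expectation of $\frac14\sum\Pi_j\cdot\theta_j\Pi_j-C\sum\theta_j$.

The pair potential is at least $v-c_0u/2$, and it carries the weight $1-(1-\theta_i)(1-\theta_j)$. This weight lies between $f_i$ and $f_j$, where $f=1-(1-\theta)^2\in[\theta,2\theta]$. It thus differs from $\min(f_i,f_j)$ by at most $2|\theta_i-\theta_j|$. Apply (v2) to the particles in $\{f>t\}$ and integrate over $t>0$. This produces the weight $\min(f_i,f_j)$ and shows that the pair terms contribute at least the expectation of
$$\frac{c_0}4\sum_{i<j}u_{ij}(\theta_i+\theta_j)-C\sum_{i<j}u_{ij}|\theta_i-\theta_j|-C\sum_j\theta_j .$$

In the middle sum use $|\theta_i-\theta_j|\le\min(1,\varepsilon|x_i-x_j|)(\theta_i+\theta_j)$. Pairs at distance at most $\varepsilon^{-1/2}$ contribute at most $\varepsilon^{1/2}m_*$. The others contribute at most
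$$C\sum_{\substack{k\in\mathbb Z^3\\|k|\ge\varepsilon^{-1/2}-2}}|k|^{-s}\sum_Q\theta(x_Q)\langle n_Q^2+n_{Q+k}^2\rangle_w\le C\varepsilon^{(s-3)/2}m_*,$$
by (3.3) at $y$ and at $y+k$. Altogether,
$$m(y)\le C\big(\varepsilon^{1/2}+\varepsilon^{(s-3)/2}\big)m_*+C_\varepsilon(1+m_*^{1/2}).$$
Taking the supremum over $y$ and fixing $\varepsilon$ small gives $m_*\le C$.

This bounds $\langle n_Q^2\rangle_w$ and the one-body part of $\langle\mathcal E[g]\rangle_w$. It also bounds the expected sum of $u_{ij}$ over $x_i\in Q$, $x_j\in Q+k$ by $C(1+|k|)^{-s}$. For such pairs,
$$\bar g(x_i,x_j)\le\int_Q\overline{g^*}(\xi,\xi+k)\,d\xi .$$
Summing over $Q$ and $k$ proves the first bound in (3.2). The second follows because the logarithm of the ratio of the two partition functions is at most $\beta\langle\mathcal E[w]\rangle_w$. ∎

## 4. A gauge transformation built from magnetic translations

After a magnetic translation we may assume $y=0$. Use cylindrical coordinates $(r,\vartheta,z)$ and put $\sigma=r^2$, so that $d=(\sigma^2+z^2)^{1/2}$. Fix a smooth $\chi$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[\frac34,\infty)$. Define
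$$L=\ln R,\qquad\varphi=L\,\chi\Big(\frac{\ln d}L\Big),\qquad\Omega=\frac2b\,\partial_\sigma\varphi,\qquad\lambda=\varphi-\frac{b\sigma}2\,\Omega,$$
$$\Phi_t(r,\vartheta,z)=(r,\vartheta+t\Omega,z),\qquad U_t\psi=e^{it\lambda}\,\psi\circ\Phi_t .$$

The maps $\Phi_t$ form a smooth volume-preserving flow. The unitary $U_t$ equals $e^{itL}$ on $D_{\sqrt R}$ and the identity outside $D_R$, and it commutes with $V$. Its generator is
$$\varphi+b^{-1}(\partial_1\varphi\,\Pi_2-\partial_2\varphi\,\Pi_1).$$
For constant $\varphi$ this expression generates a gauge transformation. For $\varphi$ linear in $x_\perp$ it generates a magnetic translation.

The components of $\Pi$ are $\Pi_r=-i\partial_r$, $\Pi_\vartheta=-ir^{-1}\partial_\vartheta-br/2$ and $\Pi_z=-i\partial_z$. Using $-i\partial_\vartheta=r\Pi_\vartheta+b\sigma/2$ and $\partial_r\varphi=br\Omega$, we obtain the exact identities
$$\begin{aligned}\Pi_\vartheta U_t&=U_t\Pi_\vartheta,\\ \Pi_rU_t&=U_t\big(\Pi_r+t\,r(\partial_r\Omega)\Pi_\vartheta\big),\\ \Pi_zU_t&=U_t\big(\Pi_z+t\,r(\partial_z\Omega)\Pi_\vartheta+t\,\partial_z\varphi\big).\end{aligned}\tag{4.1}$$
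An ordinary gauge transformation would produce the term $t\,\partial_r\varphi$. Its cancellation is where $b\ne0$ is used.

Let $\omega=d^{-1}\mathbf 1\{\sqrt R\le d\le R\}$. Derivatives of $\varphi$ of order $k=1,2$ in $(\sigma,z)$ are $O(\omega^k)$. Since $\sigma\le d$,
$$|\Omega|+r|\nabla\Omega|+|\partial_z\varphi|\le C\omega .\tag{4.2}$$
For axially symmetric integrands $dx=\pi\,d\sigma\,dz$, so the integrals become two-dimensional:
$$\int\omega^2\le CL,\qquad\int\omega^3\le C\Delta,\qquad\text{where }\Delta=R^{-1/2}.\tag{4.3}$$
These bounds also hold for $\omega^*$ and $\omega^{**}$, because $|\nabla d|\le C(1+\sqrt d)$.

The horizontal part of $\Phi_t$ is $e^{it\Omega}(x_1+ix_2)$. Hence, for $|t|\le1$ and $R$ large,
$$D\Phi_t=1+O(\omega),\qquad\partial_t^kD\Phi_t=O(\omega^k)\ \ (k\ge1),\qquad|\Phi_tx-x|\le1 .\tag{4.4}$$
In particular $\Phi_t$ changes distances by a factor between $\frac23$ and $\frac32$, and $\mathbf U_t$ preserves the form domain.

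**Lemma 5.** Let $K(t)=\mathbf U_t^*K\mathbf U_t$. There are symmetric forms $K_1,K_2$ such that, with $P(t)=K+tK_1+t^2K_2$ and for $|t|\le1$,
$$\pm K_k\le C\mathcal E[\omega^k],\qquad\pm\big(K(t)-P(t)\big)\le C\mathcal E[\omega^3],\tag{4.5}$$
$$\mathbf U_t\,\mathcal E[\omega^k]\,\mathbf U_t^*\le C\mathcal E[(\omega^*)^k].\tag{4.6}$$

*Proof.* By (4.1) the transformed kinetic energy is a quadratic polynomial in $t$, and (4.2) bounds its coefficients.

The transformed pair potential is $v(\xi(t))$, where $\xi(t)=\Phi_{-t}x-\Phi_{-t}x'$. Integrating (4.4) along the segment from $x$ to $x'$ gives
$$|\partial_t^k\xi|\le C|x-x'|\,\overline{\omega^k}(x,x').$$
By Hölder's inequality $\overline{\omega^j}\;\overline{\omega^k}\le\overline{\omega^{j+k}}$. The chain rule and (v1) then give
$$|\partial_t^kv(\xi(t))|\le Cu(|x-x'|)\,\overline{\omega^k}(x,x'),\qquad k=1,2,3.$$
Taylor's formula proves (4.5).

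For (4.6), apply (4.1) to the one-body terms, noting that $\omega\circ\Phi_t=\omega$. For the pair terms, $u_{ij}$ changes by a bounded factor, and each point of the segment moves by at most one. ∎

## 5. Power-law decay

We cannot continue $K(t)$ to complex $t$, since $v$ need not be analytic. We continue its Taylor polynomial $P$ instead. The remainder is harmless because the deformation starts only at $d=\sqrt R$.

Let $\Gamma=e^{-\beta K}/Z$, with expectation $\langle\cdot\rangle$. Let $O$ be $(0,R)$-charged with $\|O\|\le1$. Replacing $O$ by $O^*$ if necessary, assume $q\ge1$.

**Step 1: complex parameters.** For $\zeta=t-i\tau$ with $|t|,|\tau|\le1$, (4.5) gives
$$\operatorname{Re}P(\zeta)=P(t)-\tau^2K_2\ge K(t)-C\mathcal E[\tau^2\omega^2+\omega^3].$$
Conjugate by $\mathbf U_t$ and apply (4.6), (3.2) and (4.3). Lemma 4 applies because $\omega\le R^{-1/2}$. The result is
$$\operatorname{Tr}e^{-\beta\operatorname{Re}P(\zeta)}\le Z\exp(C_1\tau^2L+C\Delta).\tag{5.1}$$

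**Step 2: real parameters.** Put $Z_t=\operatorname{Tr}e^{-\beta P(t)}$. The relative entropy of $\mathbf U_t^*\Gamma\mathbf U_t$ with respect to $e^{-\beta P(t)}/Z_t$ equals
$$\ln(Z_t/Z)+\beta\big\langle\mathbf U_t(P(t)-K(t))\mathbf U_t^*\big\rangle .$$
The second term is $O(\Delta)$ by Lemmas 4 and 5. The first is at most $C\Delta$ by (5.1). Their sum is nonnegative, so both terms are $O(\Delta)$. Pinsker's inequality gives
$$Z^{-1}\operatorname{Tr}\big(Oe^{-\beta P(t)}\big)=\langle\mathbf U_tO\mathbf U_t^*\rangle+O(\sqrt\Delta)=e^{iqLt}\langle O\rangle+O(\sqrt\Delta).\tag{5.2}$$

**Step 3: a contour shift.** Let $P_n(\zeta)$ and $O_n$ be the compressions to the span of the first $n$ eigenvectors of $K$. Define the entire function
$$f_n(\zeta)=Z^{-1}\operatorname{Tr}\big(O_ne^{-\beta P_n(\zeta)}\big).$$
Every matrix satisfies $\|e^M\|_1\le\operatorname{Tr}e^{(M+M^*)/2}$ [19, Theorem IX.3.1]. With the min–max principle and (5.1), this gives
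$$|f_n(t-i\tau)|\le Ce^{C_1\tau^2L}.$$

Let $\tau_0=1/(2C_1+2)$. For $|t|\le1$ and $0\le\tau\le\tau_0$,
$$\big|f_n(\zeta)\,e^{-iqL\zeta-L\zeta^2}\big|\le Ce^{-L(t^2+\tau-(C_1+1)\tau^2)}\le Ce^{-L(t^2+\tau/2)}.$$
Cauchy's theorem on this rectangle yields
$$\Big|\int_{-1}^1f_n(t)\,e^{-iqLt-Lt^2}dt\Big|\le CL^{-1/2}e^{-\tau_0L/2}+Ce^{-L}.\tag{5.3}$$

For real $t$, $P(t)$ is a small form perturbation of $K$, so the eigenvectors of $K$ span a form core for it. Hence $Z_{t,n}=\operatorname{Tr}e^{-\beta P_n(t)}$ increases to $Z_t$. The relative entropy of the compressed Gibbs state with respect to the full one is $\ln(Z_t/Z_{t,n})\to0$. Thus $f_n(t)$ converges boundedly to the left side of (5.2).

Since $\int_{-1}^1e^{-Lt^2}dt\ge cL^{-1/2}$, (5.2) and (5.3) give
$$|\langle O\rangle|\le C\big(e^{-\eta L}+\sqrt\Delta\big)\le CR^{-\eta},\qquad\eta=\tau_0/2\le\tfrac14 .\tag{5.4}$$
This is uniform in the cutoff $N$. Letting $N\to\infty$ proves (2.2) in case (a).

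**Proof of Theorem 3.** Lemma 4 holds in the plane, with $s-2$ in place of $s-3$ in its proof. In Section 4 take
$$L=R^{1/2},\qquad\varphi=L\,\chi(r/R),\qquad\omega=R^{-3/2}\mathbf 1\{r\le R\}.$$
Then (4.2) and (4.4) hold, and $\int\omega^2\le CL$. Let $P$ be the Taylor polynomial of $K(t)$ of degree $k-1$, where $k\ge3$. The proof of Lemma 5 bounds its $j$-th coefficient by $C\mathcal E[\omega^j]$ and the remainder by $C\mathcal E[\omega^k]$.

Since $|\operatorname{Re}\zeta^j-t^j|\le C\tau^2$, we still have $\operatorname{Re}P(\zeta)\ge P(t)-C\tau^2\mathcal E[\omega^2]$. So the first inequality in (5.4) holds with $\Delta=R^{2-3k/2}$. As $k$ is arbitrary, the theorem follows. ∎

## 6. The canonical ensemble

Let $\Lambda$ be a cube of side $\ell>12$, and let $F_M$ be the free energy of $M$ particles.

**Lemma 6.** There is a constant $\mu_0$ such that $F_{M+1}\le F_M+\mu_0$ for all $M\le\varrho|\Lambda|$.

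*Proof.* Placing the particles in well separated balls of fixed size shows $F_M\le C|\Lambda|$. Together with (v2) and (3.1) for $W=1$, this gives
$$\langle\mathcal E[1]\rangle_M\le C|\Lambda|.\tag{6.1}$$

We open a hole and insert a particle. Choose a smooth $h$ on $[0,\infty)$ with $h(0)=1$, $\frac12\le h'\le1$, and $h(r)=r$ for $r\ge3$. Suppose $B=B(y,3)$ has closure in $\Lambda$, and use the symmetric gauge centred at $y$. For unit vectors $\nu$ put
$$(J\psi)(y+h(r)\nu)=\frac r{h(r)\sqrt{h'(r)}}\,\psi(y+r\nu),$$
and set $J\psi=0$ on $B(y,1)$. Then $J$ is an isometry that changes nothing outside $B$. By Hardy's inequality,
$$\int_B|\Pi J\psi|^2\le C\int_B\Big(|\nabla\psi|^2+\frac{|\psi|^2}{|x-y|^2}\Big)\le C\int_B\big(|\Pi\psi|^2+|\psi|^2\big).$$
Functions vanishing near $y$ are dense in $H_0^1(\Lambda)$, so $J$ preserves this space. The underlying map of points shrinks distances by at most a factor two. It therefore increases each $u_{ij}$ by at most a constant factor.

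Let $f$ be a fixed normalized smooth bump supported in $B(y,\frac12)$. The map $a^*(f)J^{\otimes M}$ is an isometry into the $(M+1)$-particle space, so it preserves entropy. It raises the energy by at most a constant times
$$1+\sum_j\Big(\Pi_j\cdot\mathbf 1_B(x_j)\Pi_j+(1+|x_j-y|)^{-s}\Big)+\sum_{i<j}u_{ij}\big(\mathbf 1_B(x_i)+\mathbf 1_B(x_j)\big).$$
Average over $y$ in the concentric cube of side $\ell/2$. By (6.1) the averaged expectation is bounded, and the variational principle finishes the proof. ∎

Choose $\mu=\mu_0+\beta^{-1}\ln2$. In the Gibbs state of $K$ on $\{\mathcal N\le N\}$, each sector then has at least twice the probability of the preceding one. So $\mathcal N=N$ has probability at least $\frac12$. If $O$ is charged, so is $O\,\mathbf 1(\mathcal N=N)$. Thus (5.4) proves (2.2) in case (b). The bound $\langle n_Q^2\rangle\le C$ transfers in the same way.

## 7. Eigenvalues of the density matrices

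Tile a cube $\Lambda$ of large side $\ell$ by congruent cubes $Q$ of side between $\frac12$ and $1$, with centres $y_Q$. Put $R_1=\ell^{1/2}$ and $R_2=\ell^{1/10}$. Let $\delta_Q=\max_{i}\delta_{R_i}(y_Q)$ if $\operatorname{dist}(y_Q,\partial\Lambda)>3R_1$, and $\delta_Q=1$ otherwise. The cubes of the second kind form a fraction $O(\ell^{-1/2})$ of all cubes.

**Lemma 7.** Suppose $\ell^{-1/4}\le\varepsilon\le1$ and
$$\sum_Q\langle n_Q^{5/3}\rangle\le C|\Lambda|,\qquad\sum_Q\delta_Q^2\le C\varepsilon^2|\Lambda| .$$
Then $\|\gamma^{(1)}\|$ for bosons, and $\|\gamma^{(2)}\|$ for fermions, is at most $C\varepsilon^{2/5}|\Lambda|$.

*Proof.* We suppress spin. For fermions we must bound $\langle B^*B\rangle$ for
$$B=\iint\Psi(x,x')\,a(x')a(x)\,dx\,dx',\qquad\|\Psi\|_2\le1 .$$
By the triangle inequality we may treat separately the parts of $\Psi$ with $|x-x'|\le3R_2$ and $|x-x'|>3R_2$. Use $R=R_1$ for the first part and $R=R_2$ for the second. Let $x\in Q$. By (2.1), in the first case both particles lie in $D_{\sqrt R}(y_Q)$. In the second case $x$ lies there and $x'$ lies outside $D_R(y_Q)$.

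Let $B_Q$ be the part of $B$ with $x\in Q$, and let $\kappa_Q$ be the $L^2$ norm of its kernel. Then $\sum\kappa_Q^2\le1$. Since $\|a(f)\|=\|f\|_2$, Cauchy–Schwarz gives $B_Q^*B_Q\le\kappa_Q^2n_Q$.

Set $\hat B_Q=B_Q\mathbf 1(n_Q\le m)$ and $\hat B=\sum\hat B_Q$. Then $\|\hat B_Q\|\le\kappa_Q\sqrt m$, and
$$\langle(B-\hat B)^*(B-\hat B)\rangle\le\sum_Q\langle n_Q\mathbf 1(n_Q>m)\rangle\le Cm^{-2/3}|\Lambda| .$$

To estimate $\langle\hat B_{Q'}^*\hat B_Q\rangle$, split off the part of the kernel of $B_{Q'}$ with $x'\in B(y_Q,2R_1)$. If $Q'$ meets that ball, split off the whole kernel. Call the norm of this part $\kappa_{Q',Q}$, so that $\sum_{Q,Q'}\kappa_{Q',Q}^2\le CR_1^3$. The remaining product is $(y_Q,R)$-charged, with $q=-2$ or $q=-1$. Therefore
$$|\langle\hat B_{Q'}^*\hat B_Q\rangle|\le m\,\kappa_Q\big(\delta_Q\kappa_{Q'}+\kappa_{Q',Q}\big).$$
Summing and using Cauchy–Schwarz,
$$\langle\hat B^*\hat B\rangle\le Cm\big(\varepsilon|\Lambda|+|\Lambda|^{1/2}R_1^{3/2}\big)\le Cm\varepsilon|\Lambda| .$$
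Choose $m=\varepsilon^{-3/5}$.

For bosons use $B=a(f)$, $B_Q=a(\mathbf 1_Qf)$, $\kappa_Q=\|\mathbf 1_Qf\|_2$ and $R=R_1$. All the displayed estimates remain valid. ∎

By Lemma 4 and (2.2), we may take $\varepsilon=\ell^{-\eta/10}$. This proves (2.3) and completes the proof of Theorem 1.

## 8. Coulomb matter: proof of Theorem 2

Let $\mathcal T=\sum_j\Pi_j^2$ and
$$r_j=\tfrac14\min\Big(1,\min_{i\ne j}|x_i-x_j|\Big).$$

### 8.1 Global bounds

We claim that
$$\Big\langle\mathcal T+\sum_jr_j^{-1}+\sum_Qn_Q^{5/3}\Big\rangle\le C|\Lambda|,\qquad\langle V_C\rangle\le C|\Lambda|,\tag{8.1}$$
where $n_Q$ counts electrons. We use two standard results [20, Chapters 4 and 5].

* *Magnetic Lieb–Thirring inequality.* For electrons and $W\ge0$, $\ \sum_i(\Pi_i^2-W(x_i))\ge-C\int W^{5/2}$.
* *Baxter–Lieb–Yau inequality.* Let $d_i$ be the distance from electron $i$ to the nearest nucleus, and $D_k$ the distance from nucleus $k$ to the nearest other nucleus. If all nuclei have charge $Z$, then
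$$V_C\ge-(2Z+1)\sum_id_i^{-1}+\frac{Z^2}8\sum_kD_k^{-1}.$$

For unequal charges $Z_k\le Z$, independently give nucleus $k$ the charge $Z$ with probability $Z_k/Z$, and delete it otherwise. The mean Coulomb energy is $V_C$. Deletion only increases $d_i$, and a nucleus and its nearest neighbour both survive with probability at least $Z^{-2}$. Hence
$$V_C\ge-C\sum d_i^{-1}+c\sum D_k^{-1}.$$

Let $d_i'$ be the distance from electron $i$ to the nearest other electron. For every $\varepsilon>0$,
$$\sum_i\big(d_i^{-1}+d_i'^{-1}\big)\le\varepsilon\mathcal T+C_\varepsilon N .$$
For $d_i$, apply the Lieb–Thirring inequality to a multiple of the inverse distance to the nuclei, cut off at distance one. For $d_i'$, split the electrons randomly into two groups, treat the second group as fixed points, and average, as in [21].

Suppose the particle nearest to nucleus $k$ is electron $i$, at distance $a$. Then either $D_k\le2a$, or $k$ is the unique nucleus nearest to $i$. Consequently
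$$\sum r_j^{-1}\le C\Big(N+\sum d_i^{-1}+\sum d_i'^{-1}+\sum D_k^{-1}\Big).$$
Combining these estimates gives $H_C\ge c\,(\mathcal T+\sum r_j^{-1})-CN$.

For an upper bound, put each nucleus and its neutralizing electrons in a separate ball, with radial densities on disjoint concentric shells. By Newton's theorem different balls do not interact, so the free energy is at most $C|\Lambda|$. Applying (3.1) to each species now bounds $\langle\mathcal T\rangle$, $\langle\sum r_j^{-1}\rangle$ and $\langle H_C\rangle$ by $C|\Lambda|$.

Finally, $A$ is bounded in each $Q$ after a change of gauge. Neumann bracketing and the Pauli principle give $\sum n_Q^{5/3}\le C(\mathcal T+N)$. This proves (8.1).

### 8.2 Second variation of the Coulomb energy

We smear the charges as in Onsager's lemma and transport the electric field, a device also used in [22]. Fix a configuration $\mathbf x$, and keep the radii $r_j$ fixed while deforming it. Let $g$ be a smooth radial probability density supported in the unit ball, and set
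$$g_j=r_j^{-3}g(\cdot/r_j),\qquad\nu_t=\sum_je_j\,g_j(\cdot-\Phi_tx_j).$$
By (4.4) the smeared charges are disjoint for $|t|\le1$. Newton's theorem and Thomson's principle give
$$V_C(\Phi_t\mathbf x)+c_g\sum_j\frac{e_j^2}{r_j}=\min\Big\{2\pi\int_{\mathbb R^3}|F|^2:\operatorname{div}F=\nu_t\Big\},\tag{8.2}$$
where $c_g$ is the self-energy of $g$. Let $F_0$ be the minimizer at $t=0$.

With $\xi_j=\Phi_tx-\Phi_tx_j$, define
$$Y_t(x)=\sum_je_j\,g_j(\xi_j)\,D\Phi_t(x)^{-1}\partial_t\xi_j,\qquad G_t=D\Phi_t\Big(F_0+\int_0^tY_{t'}\,dt'\Big).$$
Since $\Phi_t$ preserves volume, every vector field $Y$ satisfies
$$\operatorname{div}\big[(D\Phi_t\,Y)\circ\Phi_t^{-1}\big]=(\operatorname{div}Y)\circ\Phi_t^{-1}.$$
The velocity field of the flow is divergence free, so this identity gives $\operatorname{div}Y_t=\partial_t(\nu_t\circ\Phi_t)$. Applying it once more shows that $G_t\circ\Phi_t^{-1}$ has divergence $\nu_t$. Thus (8.2) is at most $2\pi\int|G_t|^2$, with equality at $t=0$.

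The $j$-th term of $Y_t$ is supported in $B_j=B(x_j,2r_j)$, and these balls are disjoint. On $B_j$, (4.4) gives $|\partial_t^k\xi_j|\le Cr_j\,\omega^*(x)^k$. Hence, for $k=0,1,2$,
$$|\partial_t^kG_t|\le C(\omega^*)^k\,\mathfrak e^{1/2},\qquad\text{where }\ \mathfrak e=|F_0|^2+\sum_jr_j^{-4}\mathbf 1_{B_j}.$$
It follows that
$$V_C(\Phi_t\mathbf x)+V_C(\Phi_{-t}\mathbf x)-2V_C(\mathbf x)\le Ct^2\int(\omega^*)^2\,\mathfrak e .\tag{8.3}$$
The density $\mathfrak e$ does not depend on the centre of the deformation. By (8.1) and (8.2), $\langle\int\mathfrak e\rangle\le C|\Lambda|$.

### 8.3 Conclusion

Let $R\in\{R_1,R_2\}$, and consider the centres $y_Q$ at distance more than $3R_1$ from $\partial\Lambda$. Centre the construction of Section 4 at $y_Q$. Let it act on a particle of charge $e$ by $\psi\mapsto e^{ite\lambda}\psi\circ\Phi_t$. The flow is the same for all species, and (4.1) holds with $e\,\partial_z\varphi$ in place of $\partial_z\varphi$.

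Call the resulting many-body unitary $\mathbf U_{Q,t}$, and let $S_Q(t)$ be the relative entropy of $\mathbf U_{Q,t}\Gamma\mathbf U_{Q,t}^*$ with respect to the Gibbs state $\Gamma$. Then
$$S_Q(t)=\beta\langle\mathbf U_{Q,t}^*H_C\mathbf U_{Q,t}-H_C\rangle\ge0 .$$
Write $w_Q=\omega^*(\cdot-y_Q)^2$. By (4.1), (4.2) and (8.3),
$$S_Q(t)+S_Q(-t)\le Ct^2\Big\langle\sum_j\big(\Pi_j\cdot w_Q(x_j)\Pi_j+w_Q(x_j)\big)+\int w_Q\,\mathfrak e\Big\rangle .$$
By (4.3), $\sum_Qw_Q\le CL$ pointwise. With (8.1) we obtain
$$\sum_QS_Q(t)\le Ct^2L|\Lambda| .$$

Let $O_Q$ be a $(y_Q,R)$-charged electron operator of norm at most one and charge $q_Q$. Conjugation by $\mathbf U_{Q,t_Q}$ with $t_Q=\pi/(|q_Q|L)$ reverses its sign. Pinsker's inequality gives $2|\langle O_Q\rangle|^2\le S_Q(t_Q)$. The bound on $S_Q(t)$ holds for each $Q$ separately, and $t_Q\le\pi/L$, so
$$\sum_Q\delta_R(y_Q)^2\le\frac{C|\Lambda|}{\ln R}.$$
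Lemma 7 applies to the reduced electron state with $\varepsilon=(\ln\ell)^{-1/2}$. This proves Theorem 2. ∎
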